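\documentclass[11pt]{amsart}

\usepackage{amssymb,amsthm,amsmath}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}

\newcommand\N{\mathbb{N}}
\newcommand\Q{\mathbb{Q}}
\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\T{\mathbb{T}}
\newcommand\A{\mathbb{A}}
\newcommand\cO{\mathcal{O}}
\newcommand\cL{\mathcal{L}}
\newcommand\cC{\mathcal{C}}
\newcommand\cP{\mathcal{P}}
\DeclareMathOperator{\diam}{diam}

\begin{document}
\title[Invariant sets and density modulo one]{Invariant sets, the subspace theorem, and density modulo one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider expansive diagonalisable actions of $\Z^r$ by automorphisms of a torus or a solenoid, with any number of irreducible factors, each of rank at least three. We prove that every closed invariant set is a finite union of torsion cosets of subgroups, together with a set that is null for all invariant measures. In particular, every invariant measure has homogeneous support, whatever its entropy. The method also shows that
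$$
\{2^l3^m5^n(\xi_1,\ldots,\xi_k):\, l,m,n\in\N\}
$$
is dense modulo one whenever $1,\xi_1,\ldots,\xi_k$ are real algebraic numbers that are linearly independent over $\Q$, and it gives a similar result for algebraic multipliers.
\end{abstract}

\maketitle

\section{Introduction}

Our starting point is the following theorem of A.~Gorodnik and S.~Kadyrov \cite{GK}, which continues the work of H.~Furstenberg \cite{Fur}, D.~Berend \cite{BerDense} and B.~Kra \cite{Kra}:

\begin{thm}\label{th:gk}
Let $(\lambda_i,\mu_i)$, $1\le i\le k$, be multiplicatively independent pairs of real algebraic numbers of absolute value greater than one. Suppose that each pair generates a hyperbolic semigroup in the sense of \cite{GK}, and that no two pairs have Galois conjugate $u$-th powers for any $u\in\N$. If $\xi_1,\ldots,\xi_k$ are real and $\xi_i\notin\Q(\lambda_i,\mu_i)$ for some $i$, then the sums $\sum_i\lambda_i^m\mu_i^n\xi_i$, $m,n\in\N$, are dense modulo one.
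\end{thm}

These sums are a one-dimensional projection of an orbit in a product of $k$ solenoids. For one irreducible factor the closed invariant sets were found by Berend \cite{BerTori,BerSolenoid}. For products there has been no such description, as is pointed out in \cite{GK}, and the obvious guess is wrong. Indeed, answering a question of D.~Meiri and Y.~Peres \cite{MP}, F.~Maucourant \cite{Mau} showed that for any $r\ge2$ integer multipliers there is a point of $\T^{2r}$ which lies in no proper rational affine subspace and whose orbit is not dense. We show that, from rank three on, the guess becomes correct once a set of times of density zero is ignored.

A {\it solenoid} is a compact connected abelian group $\Omega$ of finite dimension, for instance a torus. A {\it torsion coset} is a translate of a closed connected subgroup by a torsion point. An action $\alpha$ of $\Z^r$ by automorphisms of $\Omega$ induces a linear action on $\widehat\Omega\otimes\overline\Q$, whose joint eigenvalues $\Z^r\to\overline\Q^\times$ we call {\it eigencharacters}. The action is {\it expansive} if some neighbourhood of $0$ contains no orbit other than $\{0\}$. For a torus this is hyperbolicity: no eigencharacter has complex absolute value identically one.

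We can now state the main theorem.

\begin{thm}\label{th:main}
Let $\alpha$ be an action of $\Z^r$ by automorphisms of a solenoid $\Omega$ such that
\begin{enumerate}
\item[(a)] the action on $\widehat\Omega\otimes\overline\Q$ is diagonalisable,
\item[(b)] every eigencharacter takes three multiplicatively independent values,
\item[(c)] $\alpha$ is expansive.
\end{enumerate}
Let $X\subset\Omega$ be closed and invariant, and let $Z$ be the closure of the set of torsion points of $X$. Then $Z$ is a finite union of torsion cosets, and every invariant probability measure on $X$ is carried by $Z$. For every neighbourhood $U$ of $Z$,
\begin{equation}\label{eq:density}
\lim_{N\to\infty}\ \sup_{x\in X}\ N^{-r}\,\#\{n\in\Z^r\cap[0,N)^r:\,\alpha^nx\notin U\}=0 .
\end{equation}
\end{thm}

There is no relation here between the rank and the dimension. The theorem applies to any product of totally irreducible Cartan actions of rank at least three, and to the natural extension of multiplication by $2,3,5$ on any $\T^k$. Two consequences are immediate. First, the support of every invariant probability measure is a finite union of torsion cosets. Second, for each $\epsilon>0$ the torsion points whose orbits are not $\epsilon$-dense lie in finitely many proper torsion cosets (take for $X$ the set of points whose orbits miss a given ball).

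The proof goes through a criterion for an individual orbit to be dense (Theorem~\ref{th:dense}), which does not need (c). Algebraic points satisfy it. So for three parameters and algebraic $\xi$'s, the terms of the sums in Theorem~\ref{th:gk} are jointly dense:

\begin{thm}\label{th:alg}
Let $\lambda_i,\mu_i,\nu_i$, $1\le i\le k$, be real algebraic numbers of absolute value greater than one, and let $\xi_{ij}$, $1\le j\le h_i$, be real algebraic numbers. Suppose that
\begin{enumerate}
\item[(a)] each triple $(\lambda_i,\mu_i,\nu_i)$ is multiplicatively independent,
\item[(b)] the triples $(\lambda_i^u,\mu_i^u,\nu_i^u)$ and $(\lambda_{i'}^u,\mu_{i'}^u,\nu_{i'}^u)$ are not Galois conjugate for $i\ne i'$ and $u\in\N$,
\item[(c)] for each $i$, the numbers $1,\xi_{i1},\ldots,\xi_{ih_i}$ are linearly independent over $\Q(\lambda_i,\mu_i,\nu_i)$.
\end{enumerate}
Then the vectors $(\lambda_i^l\mu_i^m\nu_i^n\xi_{ij})_{i,j}$, $l,m,n\in\N$, are dense in $\T^{h_1+\cdots+h_k}$. Moreover, every nonempty open set is visited for $N^{3-o(1)}$ triples with $l,m,n\le N$.
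\end{thm}

Maucourant's example shows that Theorem~\ref{th:alg} fails for general real $\xi_{ij}$. His point is extremely well approximable at every scale. We show that this is the only way for density to fail. We write $\|\cdot\|_\T$ for the distance to the nearest integer.

\begin{thm}\label{th:real}
Let $\Sigma$ be the semigroup generated by three pairwise coprime integers greater than one. For all $k\in\N$ and $\epsilon>0$ there are $c,Q,M_0>0$ such that for all $\xi\in\R^k$ and $M\ge M_0$ one of the following holds:
\begin{enumerate}
\item[(i)] the set $\{\gamma\xi:\,\gamma\in\Sigma,\ \gamma\le M\}$ is $\epsilon$-dense in $\T^k$,
\item[(ii)] $\|\gamma\,(a\cdot\xi)\|_\T\le M^{-c}$ for some $\gamma\in\Sigma$ with $\gamma\le M$ and some $a\in\Z^k$ with $0<|a|\le Q$.
\end{enumerate}
\end{thm}

The closest earlier work is that of E.~Lindenstrauss and Z.~Wang \cite{LW}. They classified the closed invariant sets in the product of two copies of a Cartan action of rank at least three, obtained the above statement on torsion points in that case, and found a non-homogeneous orbit closure in rank two. H.~Yu \cite{HYu} treated multiplication by $2,3,5$ on $\T^2$. For many factors, there are results on minimal sets \cite{BerMin,GK}, on Hausdorff dimension \cite{MP}, and on measures of positive entropy \cite{EL}. We determine the supports of invariant measures and not the measures themselves. Our constants are ineffective, and we do not know whether ``three'' can be replaced by ``two'' in our theorems.

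Section~\ref{sec:setting} describes the times at which an orbit is near a proper invariant subgroup as a union of convex subsets of $\R^r$, called cells. A point is regular if its cells are small compared with their distance from the origin. In Section~\ref{sec:cells} we deduce from the subspace theorem that the large cells in a cube of side $W$ have total diameter $O(W)$. Hence they cannot cover a two-dimensional plane. This lets us move along the kernel of a Lyapunov exponent without losing regularity (Section~\ref{sec:regular}), and it is here that rank three is needed. In Section~\ref{sec:subgroups} we show that the orbit closure of a regular point contains a coset of a nontrivial connected subgroup through a regular point. Theorem~\ref{th:main} then follows by induction in Section~\ref{sec:proof}, and the other two theorems are proved in Section~\ref{sec:mod}.

Several ideas are borrowed. The use of difference sets is due to Furstenberg \cite{Fur}. Moving along the kernel of an exponent while avoiding homogeneous sets is the strategy of \cite{LW}. The passage from differences to positive dimension and then to density follows \cite{BLMV} (see also \cite{Hoch}), and our second moment argument is of the kind used in \cite{AP,Host}. The subspace theorem was applied to periods of toral automorphisms in \cite{CRZ}. The partition in Lemma~\ref{lem:subspace} is related to the description of exceptional subspaces by vanishing subsums in \cite{EF}.

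\section{Setting}\label{sec:setting}

We work on an adelic cover of $\Omega$. Let $E\ne0$ be a finite-dimensional vector space over $\Q$, with a linear action $\alpha$ of $\Z^r$ which is diagonalisable over $\overline\Q$ and satisfies condition (b) of Theorem~\ref{th:main}. We also assume that
\begin{equation}\label{eq:neat}
\hbox{the eigenvalues of the maps $\alpha^n$ generate a torsion-free group.}
\end{equation}
This can always be arranged by passing to a subgroup $u\Z^r$. We have $E=K_1\oplus\cdots\oplus K_k$, where $\alpha^n$ acts on the number field $K_i$ as multiplication by $\zeta_i(n)$, and $K_i=\Q(\zeta_i(\Z^r))$. Summands may be repeated.

Let $\A$ be the ring of adeles of $\Q$. Put $E_\A=E\otimes\A=\prod_i\A_{K_i}$ and $\Omega_E=E_\A/E$. The characters of the compact group $\Omega_E$ are the maps $x\mapsto\psi(f(x))$, $f\in E^*$, where
$$
\psi(a)=e\Big(a_\infty-\sum_{p<\infty}\{a_p\}_p\Big),\qquad e(\theta)=e^{2\pi\sqrt{-1}\,\theta},
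$$
and $\{\cdot\}_p$ is the $p$-adic fractional part. For a subspace $F\subset E$, the subgroup $\Omega_F\subset\Omega_E$ has annihilator $F^\perp$, and $\Omega_E/\Omega_F=\Omega_{E/F}$.

For a place $v$ of a number field $K$ over $p\le\infty$, the absolute value $|\cdot|_v$ extends $|\cdot|_p$, and $d_v=[K_v:\Q_p]$. The {\it exponents} $\chi_{i,v}(n)=\log|\zeta_i(n)|_v$ extend to linear forms on $\R^r$, and $\sum_vd_v\chi_{i,v}=0$. Let $S_i$ be the finite set of places of $K_i$ that are archimedean or have $\chi_{i,v}\ne0$. We write $|\cdot|$ for the maximum norm, and introduce the seminorms
$$
\rho_i(w)=\max_v|\chi_{i,v}(w)|,\qquad w\in\R^r .
$$
The logarithmic embedding of the $S_i$-units has finite kernel and discrete image. So by (b) the kernel of $\rho_i$ has codimension at least three.

Choose a set $\cL$ of linear forms of equal Euclidean length, one on each ray that contains a nonzero exponent. We take them so short that each nonzero exponent is $\chi_{i,v}=c_{i,v}\ell$ with $\ell\in\cL$ and $c_{i,v}\ge1$. Then
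$$
E_\A=V_0\times\prod_{\ell\in\cL}V_\ell ,
$$
where $V_\ell$ is the product of the fields $K_{i,v}$ whose exponents lie on the ray of $\ell$, and $V_0$ is the restricted product of those with zero exponent. The group $V_0$ consists of the vectors with relatively compact orbits, and it has a basis of invariant neighbourhoods of $0$. For $z\in E_\A$ we denote by $z^0$ its component in $V_0$, and put
$$
\|z\|_\ell=\max_{K_{i,v}\subset V_\ell}|z_{i,v}|_v^{1/c_{i,v}},\qquad \|z\|=\max_{\ell\in\cL}\|z\|_\ell .
$$
These functions satisfy the triangle inequality, and $\|\alpha^nz\|_\ell=e^{\ell(n)}\|z\|_\ell$.

Next we parametrise the lattice points near $\ker\ell$. Fix a basis $e_1,\ldots,e_r$ of $\Z^r$ with $\ell(e_r)>0$. If the hyperplane $\ker\ell$ is rational, we take $e_1,\ldots,e_{r-1}$ in it. Let
$$
P_\ell=\{n\in\Z^r:\,-\ell(e_r)<\ell(n)\le0\},
$$
and let $\phi_\ell:\Z^{r-1}\to P_\ell$ be the bijection that sends $m$ to the point of $P_\ell$ whose first $r-1$ coordinates in this basis are $m$. Let $\Phi$ consist of the maps $\phi_\ell$ and the identity of $\Z^r$. We fix $\kappa\in\N$ which is a Lipschitz constant for all of them. Cubes such as $[0,N)^d$ in the domain $\Z^d$ of $\phi\in\Phi$ are understood as sets of lattice points. For any such cube $Q$ of side $W$, any $w\in\R^r$ and any $L\ge1$,
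\begin{equation}\label{eq:plane}
\#\{m\in Q:\,\rho_i(\phi(m)-w)\le L\}\ll (L/W)^2\,\#Q .
\end{equation}
Indeed, $\phi$ is at bounded distance from a linear map whose image has codimension at most one. The pull-back of $\rho_i$ under this map has kernel of codimension at least two, so it is a norm on some coordinate plane. Each translate of that plane contains $O(L^2)$ of the points counted.

We now define cells. A {\it test} is a pair $\tau=(\pi,a)$, where $a\in\N$ and $\pi$ is a nonzero equivariant linear map from $E$ to one of the $K_i$. When a test is fixed, we drop the index $i$. A {\it lift} of $x\in\Omega_E$ is a representative $z\in\A_K$ of $\pi(x)\in\A_K/K$ such that $|z_v|_v\le1$ for $v\notin S$. Two lifts differ by an element of the ring $\cO_S$ of $S$-integers. Each lift gives a {\it cell} of $x$, namely the convex set
$$
C(z)=\{w\in\R^r:\,|z_v|_v\,e^{\chi_v(w)}<a\ \hbox{ for all }v\in S\}.
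$$
Cells of different lifts are counted separately, and the diameter of a cell is always measured with $\rho$. The cells of $\alpha^nx$ are the sets $C(z)-n$. By the product formula,
\begin{equation}\label{eq:max}
\sum_{v\in S}d_v\max\{\chi_v(w),\chi_v(w')\}=\frac12\sum_{v\in S}d_v|\chi_v(w-w')|\ge\frac12\rho(w-w').
\end{equation}
Hence every nonempty cell satisfies
\begin{equation}\label{eq:norm}
\prod_{v\in S}|z_v|_v^{d_v}\ll_\tau e^{-\diam C(z)/2}.
\end{equation}

Enumerate the tests as $\tau_1,\tau_2,\ldots$. For a point or a subset $Y$ of $\Omega_E$, let $\Delta_j(Y,W)\in[0,\infty]$ be the supremum of the diameters of those cells of points of $Y$, for the tests $\tau_1,\ldots,\tau_j$, which meet $[-W,W]^r$. We call $Y$ {\it regular} if
$$
\Delta_j(Y,W)=o(W)\quad\hbox{as $W\to\infty$, for every $j$.}
$$
Clearly $\Delta_j(\alpha^nY,W)\le\Delta_j(Y,W+|n|)$. Lifts and cells are defined by open conditions, so $\Delta_j(x,W)$ is lower semicontinuous in $x$. In particular, the closure of a regular set is regular.

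We shall use three known results. For a vector $b$ over $K$ we put $|b|_S=\max_{t}\max_{v\in S}|b_t|_v$.

\begin{thm}[Schmidt, Schlickewei; see {\cite[Ch.~7]{BG}}]\label{th:sub}
Let $S$ be a finite set of places of a number field $K$ containing the archimedean ones, and let $q\ge2$. For $v\in S$ let $L_{v,1},\ldots,L_{v,q}$ be linearly independent linear forms in $q$ variables whose coefficients are algebraic elements of $K_v$. For every $\epsilon>0$, the nonzero $b\in\cO_S^q$ with
$$
\prod_{v\in S}\prod_{j=1}^q|L_{v,j}(b)|_v^{d_v}<|b|_S^{-\epsilon}
$$
lie in finitely many proper subspaces of $K^q$.
\end{thm}

\begin{thm}[Linear forms in logarithms; see \cite{BW,KYu}]\label{th:baker}
Let $v$ be a place of a number field $K$ and $\sigma:\Z^r\to K^\times$ a homomorphism. There is $A>0$ such that $|\sigma(n)-1|_v\ge(2+|n|)^{-A}$ whenever $\sigma(n)\ne1$.
\end{thm}

\begin{thm}[Weyl; see {\cite[Prop.~4.3]{GT}}]\label{th:weyl}
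For every $h_1\in\N$ there is $\delta>0$ such that the following holds for all large $J$. If $\theta_0,\ldots,\theta_{h_1}\in\R$ and
$$
\Big|\sum_{0\le j<J}e\Big(\sum_{h=0}^{h_1}\theta_h\binom jh\Big)\Big|>J^{1-\delta},
$$
then there is an integer $1\le q\le J^{1/2}$ with $\|q\theta_h\|_\T\le J^{1/2-h}$ for $1\le h\le h_1$.
\end{thm}

\section{Counting of large cells}\label{sec:cells}

The purpose of this section is to prove

\begin{prop}\label{prop:cells}
For every test $\tau$ there is $c_\tau>0$ with the following property. Let $0<\delta<1$, and let $W$ be large in terms of $\tau$ and $\delta$. Then for all $x\in\Omega_E$,
$$
\sum_C\min\{\diam C,W\}\le c_\tau W,
$$
where $C$ runs over the cells of $x$ for $\tau$ that meet $[-W,W]^r$ and have diameter at least $\delta W$.
\end{prop}

It is essential that $c_\tau$ does not depend on $\delta$. We begin with a statement about $S$-integers.

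\begin{lem}\label{lem:subspace}
Fix $K$, $S$ and a finite set $I\ne\emptyset$. Suppose that for a sequence of $W\to\infty$ we are given distinct $b_t\in\cO_S$ and real numbers $u_{t,v}=O(W)$, where $t\in I$ and $v\in S$, such that
$$
\log|b_t-b_{t'}|_v\le\max\{u_{t,v},u_{t',v}\}+O(1).
$$
For $I'\subset I$ put $h(I')=-\sum_{v\in S}d_v\min_{t\in I'}u_{t,v}$. Then along a subsequence
$$
\sum_{t\in I}h(\{t\})\le h(I)+o(W).
$$
\end{lem}

\begin{proof}
We use induction on $\#I$, the case $\#I=1$ being trivial. Let $\#I\ge2$. After a translation we have $b_{t_0}=0$ for a fixed $t_0\in I$. The vector $b=(b_t)$ is then nonzero, and $|b|_S\le e^{O(W)}$. Let $U\subset K^I$ be a minimal subspace that contains $b$ for infinitely many $W$, and keep only these $W$. Each proper subspace of $U$ then contains $b$ for only finitely many $W$. Let $q=\dim U\ge1$, let $\mathbf 1=(1,\ldots,1)$, and let $\tilde U=U\oplus K\mathbf 1$.

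The coordinate functions $X_t$ are nonzero on $\tilde U$ and span $\tilde U^*$. Choose a basis from among them, and let $0=F_{-1}\subset F_0\subset\cdots\subset F_q=\tilde U^*$ be the flag that it generates. The sets
$$
I_j=\{t\in I:\,X_t\in F_j\setminus F_{j-1}\},\qquad 0\le j\le q,
$$
form a partition of $I$ into at least two nonempty parts. Any choice of one index from each part gives a basis of $\tilde U^*$.

For $v\in S$ let $t(j,v)$ minimise $u_{t,v}$ over $I_j$, and let $j_v$ be such that $t(j_v,v)$ minimises it over $I$. We may assume that these indices do not depend on $W$. The $q$ forms
$$
L_{v,j}=X_{t(j,v)}-X_{t(j_v,v)},\qquad j\ne j_v,
$$
are independent on $\tilde U$ and vanish at $\mathbf 1$, so they are independent on $U$. By assumption $\log|L_{v,j}(b)|_v\le u_{t(j,v),v}+O(1)$. Therefore
$$
\sum_{v\in S}\sum_{j\ne j_v}d_v\log|L_{v,j}(b)|_v\le h(I)-\sum_{j=0}^qh(I_j)+O(1).
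$$
The left-hand side is at least $-o(W)$. For $q=1$ this follows from the product formula. For $q\ge2$ it follows from the minimality of $U$ and Theorem~\ref{th:sub}, with $q$ of the $X_t$ as coordinates on $U$. Thus $\sum_jh(I_j)\le h(I)+o(W)$. It remains to apply the inductive hypothesis to each $I_j$ in turn.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cells}]
Let $C(z_t)$, $t\in I$, be some of the cells in the sum, and put $D_t=\min\{\diam C(z_t),W\}$. Pick $w_t\in C(z_t)$ with $|w_t|\le W$. By convexity there is $w_t'\in C(z_t)$ with $\rho(w_t-w'_t)=D_t/3$. Fix $t_0\in I$ and set
$$
b_t=z_t-z_{t_0}\in\cO_S,\qquad u_{t,v}=-\max\{\chi_v(w_t),\chi_v(w'_t)\}.
$$
The $b_t$ are distinct. They satisfy the inequality assumed in Lemma~\ref{lem:subspace}, because $|z_{t,v}|_v<ae^{u_{t,v}}$. We have $|u_{t,v}|\ll W$, so $h(I)\le cW$ with $c$ depending only on $\tau$. By \eqref{eq:max}, $h(\{t\})\ge D_t/6$.

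Take $c_\tau=6c+1$. If the proposition fails for some $\delta$ and arbitrarily large $W$, then $\sum_{t\in I}D_t>c_\tau W$ for a family of at most $c_\tau/\delta+1$ cells. Along a subsequence $\#I$ is constant, and the lemma gives $\sum_tD_t\le6cW+o(W)$. This is a contradiction.
\end{proof}

\section{Existence of regular points}\label{sec:regular}

Here we show that the absence of large cells at one scale produces many points that have no large cells at any smaller scale. These points can be found along any of the sets $P_\ell$.

\begin{prop}\label{prop:descent}
Let $\phi:\Z^d\to\Z^r$ belong to $\Phi$, and let $N_s\to\infty$ be powers of two. Let $B_s\subset\Omega_E$ be finite sets of bounded cardinality such that
\begin{equation}\label{eq:hyp}
\Delta_j(B_s,2\kappa N_s)=o(N_s)\quad\hbox{for every $j$.}
\end{equation}
Then there are $G_s\subset[0,N_s)^d$ with $\#G_s=N_s^{d-o(1)}$ such that the sets $Y_s=\bigcup_{m\in G_s}\alpha^{\phi(m)}B_s$ have the following properties.
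\begin{enumerate}
\item[(i)] For every $j$ there is $W_j$ such that $\Delta_j(Y_s,L)\le L/j$ for all large $s$ and all $L\in[W_j,N_s]$.
\item[(ii)] Every limit point of a sequence $y_s\in Y_s$ is regular.
\item[(iii)] If all $B_s$ are equal to one regular set $B$, then $\bigcup_sY_s$ is regular.
\end{enumerate}
\end{prop}

\begin{proof}
We shall choose increasing powers of two $\Lambda_j\ge2j$ and increasing thresholds $W_j\ge\Lambda_j^2$. Two subsets of $\R^r$ are called {\it $L$-close} if they contain points $w$ and $w'$ with $|w-w'|\le L$. Fix $s$ and $j$ for the moment, and write $\Lambda=\Lambda_j$. By a cell we mean a cell of a point of $B_s$ for one of $\tau_1,\ldots,\tau_j$. A dyadic cube $Q\subset\Z^d$ of side $W$ is {\it $j$-good} if every cell that is $W$-close to $\phi(Q)$ has diameter at most $W/\Lambda$. Such a cube is also $j'$-good for $j'\le j$.

Let $Q$ be a $j$-good cube of side $W\ge W_j$. Let $\cC$ be the family of cells that are $W$-close to $\phi(Q)$ and have diameter greater than $W/\Lambda^3$. They all meet a cube of side $4\kappa W$ centred at a point of $\phi(Q)$. If $W_j$ is large in terms of $\Lambda$, Proposition~\ref{prop:cells} gives
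$$
\sum_{C\in\cC}\diam C\le c_jW,\qquad\hbox{and so}\qquad\#\cC\le c_j\Lambda^3,
$$
where $c_j$ depends neither on $\Lambda$ nor on $s$. Divide $Q$ into cubes $Q'$ of side $W'=W/\Lambda^2$. Discard $Q'$ if $\phi(Q')$ is $(W'+j\diam C)$-close to some $C\in\cC$. By \eqref{eq:plane}, the proportion of discarded cubes is
$$
\ll\sum_{C\in\cC}\frac{W'^2+j^2(\diam C)^2}{W^2}\le\frac{c_j(1+j^2)}{\Lambda}.
$$
We choose $\Lambda_j$ so large that at least half of the cubes are kept.

Let $Q'$ be kept and let $W'\le L\le W$. A cell $C$ that is $L$-close to $\phi(Q')$ either has diameter at most $W'/\Lambda$, or belongs to $\cC$ and satisfies $W'+j\diam C<L$. Hence $Q'$ is $j$-good, and
\begin{equation}\label{eq:step}
\Delta_j(\alpha^{\phi(m)}B_s,L)\le L/j\quad\hbox{for $m\in Q'$ and $W'\le L\le W$.}
\end{equation}

Now we iterate. By \eqref{eq:hyp} there are $j_s\to\infty$ such that $[0,N_s)^d$ is $j_s$-good for large $s$. (For the remaining $s$ take $G_s=\{0\}$.) Start with this cube. When the current cubes have side $W\ge W_1$, subdivide each of them as above, using the largest $j\le j_s$ with $W_j\le W$. Stop when $W<W_1$, and let $G_s$ be the union of the cubes that are left.

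Fix $j\le j_s$. A step that starts from a side $W\ge W_j$ uses an index at least $j$. So (i) follows from \eqref{eq:step}. For the same reason, the number of steps is at most $\log N_s/\log\Lambda_j+O_j(1)$. Since $j$ is arbitrary, this number is $o(\log N_s)$, and so $\#G_s=N_s^{d-o(1)}$.

Property (ii) follows from (i) and lower semicontinuity. For (iii) we use (i) when $L\le N_s$, and the bound $\Delta_j(Y_s,L)\le\Delta_j(B,2\kappa L)$ when $L\ge N_s$.
\end{proof}

\section{Approximation of subgroups}\label{sec:subgroups}

Throughout this section $X\subset\Omega_E$ is a closed invariant set that contains a regular point. Our goal is

\begin{prop}\label{prop:coset}
There are a subspace $F\ne0$ of $E$ and a regular point $y$ such that $y+\Omega_F\subset X$.
\end{prop}

An {\it $\ell$-cluster} is a pair $(y,T)$, where $y\in\Omega_E$ and $T\subset V_\ell$ is a finite set containing $0$, such that each $y+t$, $t\in T$, is a regular point of $X$. The action takes clusters to clusters. We first construct clusters with many points, and then spread them over a subgroup. The next lemma magnifies small configurations to clusters.

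\begin{lem}\label{lem:blow}
Let $Y\subset X$ be regular, $\ell\in\cL$, $q\in\N$, and $0<\epsilon_s\to0$. Let $y_s\in Y$ and $z_{s,1},\ldots,z_{s,q}\in E_\A$ satisfy $z_{s,1}=0$ and
$$
y_s+z_{s,h}\in Y,\qquad\|z_{s,h}\|\le\epsilon_s,\qquad z_{s,h}^0\to0\qquad(1\le h\le q).
$$
Then there are an $\ell$-cluster $(y,\{t_1,\ldots,t_q\})$ and $c>0$ such that along a subsequence
$$
\|z_{s,h}-z_{s,h'}\|_\ell/\epsilon_s\to c\,\|t_h-t_{h'}\|\quad\hbox{for all $h,h'$.}
$$
\end{lem}

\begin{proof}
The forms in $\cL$ have equal length. So there are $u\in\R^r$ and $\theta>0$ such that $\ell(u)=1$ and $\ell'(u)\le1-2\theta$ for all other $\ell'\in\cL$. Let $D_s=\log(1/\epsilon_s)$, and choose $n_s\in\Z^r$ with $n_s=D_su+O(1)$. Let $N_s$ be a power of two in $[\eta D_s,2\eta D_s]$, where $\eta>0$ is small and fixed. Since $Y$ is regular, the sets $B_s=\{\alpha^{n_s}(y_s+z_{s,h}):\,h\le q\}$ satisfy \eqref{eq:hyp}. Apply Proposition~\ref{prop:descent} with $\phi_\ell$, pick $m_s\in G_s$, and put $n'_s=n_s+\phi_\ell(m_s)$. If $\eta$ is small enough, then for large $s$
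$$
\ell(n'_s)=D_s+O(1),\qquad\ell'(n'_s)\le(1-\theta)D_s\quad(\ell'\ne\ell).
$$
Hence the $V_\ell$-component of $\alpha^{n'_s}z_{s,h}$ is bounded, and all its other components tend to zero. Pass to a subsequence along which $\alpha^{n'_s}y_s\to y$, $\alpha^{n'_s}z_{s,h}\to t_h\in V_\ell$, and $\ell(n'_s)-D_s$ converges. The points $y+t_h$ lie in $X$, and they are regular by Proposition~\ref{prop:descent}(ii).
\end{proof}

\begin{lem}\label{lem:pair}
For some $\ell\in\cL$ there is an $\ell$-cluster $(y,\{0,t\})$ with $t\ne0$.
\end{lem}

\begin{proof}
Let $x\in X$ be regular. Apply Proposition~\ref{prop:descent} to $B=\{x\}$ and the identity map, and let $G=\bigcup_sG_s$. The set $Y=\{\alpha^nx:\,n\in G\}$ is regular. By \eqref{eq:plane}, $\zeta_1$ takes infinitely many values on $G$. By compactness there are $n_s,n'_s\in G$ and $z_s\to0$ in $E_\A$ such that
$$
\zeta_1(n'_s)\ne\zeta_1(n_s),\qquad\alpha^{n'_s}x=\alpha^{n_s}x+z_s .
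$$
Let $\pi_s$ be the projection to $K_1$ followed by multiplication by $\zeta_1(n_s')-\zeta_1(n_s)$. For large $s$, the component of $z_s$ in $\A_{K_1}$ is a lift of $x$ for the test $(\pi_s,1)$. If $\|z_s\|=0$, its cell is all of $\R^r$, which is impossible as $x$ is regular. So $\|z_s\|>0$, and along a subsequence $\|z_s\|=\|z_s\|_\ell$ for a fixed $\ell$. Now apply Lemma~\ref{lem:blow} with $q=2$ and $\epsilon_s=\|z_s\|$.
\end{proof}

We call a sequence of $\ell$-clusters $(y_s,T_s)$ {\it rich} if there are $R_s\to\infty$ and $c>0$ such that
\begin{equation}\label{eq:rich}
\#T_s\ge R_s^c,\qquad c\le\|t-t'\|\le R_s\quad\hbox{for distinct $t,t'\in T_s$.}
\end{equation}

\begin{lem}\label{lem:rich}
For some $\ell\in\cL$ there is a rich sequence of $\ell$-clusters.
\end{lem}

\begin{proof}
Let $(y,\{0,t\})$ be an $\ell_0$-cluster given by Lemma~\ref{lem:pair}, and let $t_{i,v}\ne0$. Apply Proposition~\ref{prop:descent} to $B=\{y,y+t\}$ and $\phi=\phi_{\ell_0}$. We obtain a regular set $Y=\bigcup_sY_s\subset X$. The vectors $\alpha^{\phi(m)}t$ stay in a compact set. So we can choose a relatively compact $\tilde Y\subset E_\A$, projecting into $Y$, such that
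$$
\alpha^{\phi(m)}t\in\tilde Y-\tilde Y\quad\hbox{for all $m\in G_s$ and all $s$.}
$$
By \eqref{eq:plane}, $\zeta_i\circ\phi$ takes at least $N_s^{2-o(1)}$ values on $G_s$. By Theorem~\ref{th:baker}, the corresponding vectors $\alpha^{\phi(m)}t$ are at mutual distances at least $N_s^{-O(1)}$. Thus $\tilde Y-\tilde Y$ has positive upper box dimension for the pseudometric $\|z-z'\|$. Hence so has $\tilde Y$. Let $c_0>0$ be smaller than the dimension of $\tilde Y$.

Fix $R\ge2$, and let $O$ be a neighbourhood of $0$ in $V_0$. Cut $\tilde Y$ into finitely many pieces so that $z^0-z'^0\in O$ for $z,z'$ in the same piece. One of the pieces has dimension greater than $c_0$. For arbitrarily small $\epsilon$, it contains more than $R^{c_0}$ points that lie in a ball of radius $\epsilon$ and are at least $\epsilon/R$ apart. Indeed, otherwise its intersection with any small ball could be covered by $R^{c_0}$ balls that are $R$ times smaller, and its dimension would be at most $c_0$.

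Put $q=\lceil R^{c_0/\#\cL}\rceil$. For each $\ell$ take a maximal subset of these points with mutual $\|\cdot\|_\ell$-distances at least $\epsilon/(2R)$. Each point is determined by its nearest neighbours in these subsets, so one of the subsets has at least $q$ elements. Let $O$ shrink and $\epsilon\to0$ along a sequence with $\ell$ constant, and apply Lemma~\ref{lem:blow} with $\epsilon_s=2\epsilon$. We get a cluster with $q$ distinct points in which the ratio of any two distances is at most $4R$. After applying a suitable $\alpha^n$, the smallest distance lies between $1$ and a constant independent of $R$. Finally, let $R\to\infty$ along a sequence with $\ell$ constant.
\end{proof}

We fix this $\ell$ for the rest of the section, and write $P=P_\ell$, $\phi=\phi_\ell$ and $d=r-1$. Let $\Gamma$ be the subgroup of $\Z^r$ generated by $P$. Write $V_\ell=\prod_{p\in\cP}V_{\ell,p}$, where $\cP$ is a finite set of places of $\Q$ and $V_{\ell,p}$ is a vector space over $\Q_p$. Let $\Sigma_p$ be the set of restrictions to $\Gamma$ of the eigencharacters of $V_{\ell,p}\otimes\overline\Q_p$. For $f\in E^*$ and $t\in V_\ell$, the adele $f(\alpha^nt)$ vanishes outside $\cP$, and
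$$
f(\alpha^nt)_p=\sum_{\sigma\in\Sigma_p}u_{p,\sigma}\,\sigma(n)\qquad(n\in\Gamma,\ p\in\cP).
$$
The coefficients $u_{p,\sigma}$ are uniquely determined, lie in a fixed finite extension of $\Q_p$, and depend linearly on $f$ and on $t$. We put
$$
|t|_f=\max_{p,\sigma}|u_{p,\sigma}|_p .
$$
For $n\in P$ we have $|\sigma(n)|_p\asymp1$, and hence $|\alpha^nt|_f\asymp|t|_f$.

The sets $G_s$ of Proposition~\ref{prop:descent} may have density tending to zero. For this reason we need an estimate with a power saving.

\begin{lem}\label{lem:sum}
There is $\delta>0$ such that for $f\in E^*$, $t\in V_\ell$ and $N\ge|t|_f\ge1$,
$$
\Big|N^{-d}\sum_{m\in[0,N)^d}\psi\big(f(\alpha^{\phi(m)}t)\big)\Big|\ll|t|_f^{-\delta}.
$$
\end{lem}

\begin{proof}
We first show that there is $A\in\N$ with the following property. For each large integer $J$ there is $g\in\Gamma$ with $|g|\le J^A$ and $|\ell(g)|\le J^{-2}$, such that the numbers $a_\sigma=\sigma(g)-1$ satisfy
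\begin{equation}\label{eq:g}
J^{-A}\le|a_\sigma|_p\le J^{-2},\qquad|a_\sigma-a_{\sigma'}|_p\ge J^{-A}\quad(\sigma'\ne\sigma)
\end{equation}
for all $p\in\cP$ and $\sigma,\sigma'\in\Sigma_p$.

The characters $\sigma$ and $\sigma/\sigma'$ of $\Gamma$ are nontrivial. For $\sigma$ this follows from (b), since $\Gamma$ has rank at least $r-1$. By \eqref{eq:neat}, their kernels have smaller rank than $\Gamma$. The real span of such a kernel does not contain $\ker\ell$: otherwise it would equal $\ker\ell$, which would then be rational, and $\Gamma$ would have rank $r-1$. It follows that each of these characters takes any given value at only $O(Q^{d-1})$ points of $\phi([0,Q)^d)$.

On the other hand, the map $n\mapsto(\ell(n),(\sigma(n))_{p,\sigma})$ sends $P$ into a bounded subset of a finite product of local fields. This subset can be cut into $J^{O(1)}$ pieces of diameter at most $J^{-3}$. Let $Q$ be a large fixed power of $J$. Then the most popular piece receives two points $n,n'\in\phi([0,Q)^d)$ at which each of the above characters takes different values. For $g=n-n'$ the upper bounds are clear, and the lower bounds follow from Theorem~\ref{th:baker}.

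Now let $D=\dim E$, and define the constants
$$
B=AD+A+2,\qquad M=B(\#\cP+1)+2,\qquad H=A(M+D+1)+2 .
$$
We may assume that $|t|_f$ is large. Put $J=\lfloor|t|_f^{1/H}\rfloor$ and take $g$ as above. We estimate the sum over a progression $n+jg$, $0\le j<J'$, where $n\in P$ and $J\le J'\le2J$. By the binomial formula,
$$
f(\alpha^{n+jg}t)_p=\sum_{h\ge0}\binom jhb_{p,h},\qquad b_{p,h}=\sum_{\sigma\in\Sigma_p}u_{p,\sigma}\sigma(n)a_\sigma^h .
$$
Here $b_{p,h}=f(\alpha^n(\alpha^g-1)^ht)_p\in\Q_p$. We set $b_{p,h}=0$ for $p\notin\cP$. We have $|b_{p,h}|_p\ll J^{H-2h}$. So the terms with $h>h_1:=M+H+D$ are integral when $p<\infty$, and contribute $O(1/J)$ when $p=\infty$. Thus
$$
\psi\big(f(\alpha^{n+jg}t)\big)=e\Big(\sum_{h=0}^{h_1}\theta_h\binom jh\Big)+O(1/J),\qquad\theta_h=b_{\infty,h}-\sum_{p<\infty}\{b_{p,h}\}_p .
$$

We look for a coefficient $\theta_h$ that violates the conclusion of Theorem~\ref{th:weyl}. Let $\omega_\infty=J^M$, let $\omega_p=1$ for $p<\infty$, and put
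$$
\beta_h=\max_p\omega_p|b_{p,h}|_p,\qquad\gamma_h=\max_{p,\sigma}\omega_p|u_{p,\sigma}\sigma(n)a_\sigma^h|_p .
$$
Then $J^H\ll\gamma_0\ll J^{M+H}$. By \eqref{eq:g} we also have
$$
J^{-A}\gamma_h\le\gamma_{h+1}\le J^{-2}\gamma_h,\qquad\beta_h\le D\gamma_h,\qquad\max_{h\le h'<h+D}\beta_{h'}\ge J^{-AD}\gamma_h .
$$
The last inequality holds because $u_{p,\sigma}\sigma(n)a_\sigma^h\prod_{\sigma'\ne\sigma}(a_\sigma-a_{\sigma'})$ is a linear combination of $b_{p,h},\ldots,b_{p,h+D-1}$ with bounded coefficients. Let $h_0$ be the last index with $\gamma_{h_0}\ge J^{AD+1}$. Then $\gamma_{h_0}<J^{B-1}$, and the choice of $H$ gives $M+1\le h_0\le M+H$. Hence there is $h$ with
$$
M+1\le h\le h_1,\qquad J\le\beta_h\le J^B .
$$
Suppose that $\|q\theta_h\|_\T\le J^{-M}$ for an integer $1\le q<J$. The rational number $\sum_{p<\infty}\{b_{p,h}\}_p$ has denominator at most $J^{B\#\cP}$, whereas $|qb_{\infty,h}|\le J^{-B\#\cP-1}$. So $q\sum_{p<\infty}\{b_{p,h}\}_p$ is an integer, and $|b_{p,h}|_p\le q<J$ for all $p<\infty$. Since $\beta_h\ge J$, we get $\|q\theta_h\|_\T=|qb_{\infty,h}|\ge J^{1-M}$, which is a contradiction. By Theorem~\ref{th:weyl}, the sum over the progression is therefore $O(J^{1-\delta'})$ for a constant $\delta'>0$.

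Finally, for $n\in P$ the set $P\cap(n+\Z g)$ is a progression with $\gg J^2$ terms, possibly infinitely many. So $P$ can be partitioned into progressions of step $g$ with lengths between $J$ and $2J$. Those that are not contained in $\phi([0,N)^d)$ cover only $O(J^{A+1}N^{d-1})$ of its points. Since $N\ge J^H\ge J^{A+2}$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:coset}]
To a rich sequence of $\ell$-clusters we attach the subspace
$$
\mathcal M=\Big\{f\in E^*:\,\max_{t\in T_s}|t|_f\to0\Big\}.
$$
It is proper, since $T_s$ contains a vector with $\|t\|\ge c$. We choose a rich sequence for which $\dim\mathcal M$ is maximal, with $R_s$ and $c$ as in \eqref{eq:rich}.

Fix $f\notin\mathcal M$. A $|\cdot|_f$-ball of radius $R_s^\eta$ can be cut into $O(R_s^{O(\eta)})$ sets of $|\cdot|_f$-diameter at most $R_s^{-\eta}$. Take $\eta>0$ so small that this number is $O(R_s^{c/4})$. We claim that for large $s$
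\begin{equation}\label{eq:noncon}
\hbox{every $|\cdot|_f$-ball of radius $R_s^\eta$ contains at most $R_s^{c/2}$ points of $T_s$.}
\end{equation}
If not, then along a subsequence there are $T'_s\subset T_s$ with $\gg R_s^{c/4}$ points and $|\cdot|_f$-diameter at most $R_s^{-\eta}$. For $t_s\in T'_s$, the clusters $(y_s+t_s,T'_s-t_s)$ form a rich sequence whose subspace contains both $\mathcal M$ and $f$. This contradicts maximality.

Let $N_s$ be a power of two with $N_s\asymp R_s^{1+\max c_{i,v}}$. For each $f$ and large $s$ we then have $|t-t'|_f\le N_s$ for $t,t'\in T_s$. We may assume that $B_s=\{y_s\}$ satisfies \eqref{eq:hyp}. Indeed, each $y_s$ is regular, so \eqref{eq:hyp} holds for some powers of two $N'_s\ge2\kappa N_s$ in place of $N_s$. By Proposition~\ref{prop:descent}(i), there are $n_s\in P$ with $\Delta_j(\alpha^{n_s}y_s,2\kappa N_s)=o(N_s)$ for all $j$. The clusters $(\alpha^{n_s}y_s,\alpha^{n_s}T_s)$ form a rich sequence with the same $R_s$ and $\mathcal M$, and we could have started with it.

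Let $G_s$ be given by Proposition~\ref{prop:descent} for $\phi$, $N_s$ and $B_s=\{y_s\}$. Let $\nu_{s,m}$ be the image in $\Omega_E$ of the uniform probability measure on $\alpha^{\phi(m)}T_s$. For $f\notin\mathcal M$,
\begin{align*}
N_s^{-d}\sum_{m\in[0,N_s)^d}|\hat\nu_{s,m}(f)|^2
&=\frac1{(\#T_s)^2}\sum_{t,t'\in T_s}N_s^{-d}\sum_{m\in[0,N_s)^d}\psi\big(f(\alpha^{\phi(m)}(t-t'))\big)\\
&\ll R_s^{-c/2}+R_s^{-\eta\delta}.
\end{align*}
Here we used \eqref{eq:noncon} for the pairs with $|t-t'|_f\le R_s^\eta$, and Lemma~\ref{lem:sum} for the others. Since $\#G_s=N_s^dR_s^{-o(1)}$, the average of $|\hat\nu_{s,m}(f)|^2$ over $G_s$ also tends to zero. As $E^*$ is countable, we can choose $m_s\in G_s$ so that $\hat\nu_{s,m_s}(f)\to0$ for all $f\notin\mathcal M$. For $f\in\mathcal M$ we have $\hat\nu_{s,m_s}(f)\to1$.

Thus $\nu_{s,m_s}$ converges to the Haar measure of $\Omega_F$, where $F=\mathcal M^\perp\ne0$. Let $y$ be a limit point of $\alpha^{\phi(m_s)}y_s$. Then $y+\Omega_F\subset X$, and $y$ is regular by Proposition~\ref{prop:descent}(ii).
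\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

We first prove the density criterion.

\begin{thm}\label{th:dense}
Every regular point of $\Omega_E$ has a dense orbit.
\end{thm}

\begin{proof}
We use induction on $\dim E$. Let $X$ be the orbit closure of a regular point. Let $F\subset E$ be a subspace of maximal dimension such that $y+\Omega_F\subset X$ for some regular $y$. By Proposition~\ref{prop:coset}, $F\ne0$.

We show that $F$ is invariant. Apply Proposition~\ref{prop:descent} to $B=\{y\}$ and the identity map. With $G=\bigcup_sG_s$, the set $\{\alpha^ny:\,n\in G\}$ is regular. Suppose that there are $n_s\in G$ for which the spaces $F_s=\alpha^{n_s}F$ are pairwise distinct. Passing to a subsequence, we may assume that $\alpha^{n_s}y$ converges to a point $y'$, which is regular. We may also assume that each $f\in E^*$ lies either in all but finitely many of the $F_s^\perp$, or in only finitely many. The forms of the first kind make up a subspace $\mathcal M$. It is contained in $F_s^\perp$ for all large $s$, so $\dim\mathcal M<\dim F^\perp$. The Haar measures of $\Omega_{F_s}$ converge to that of $\Omega_{\mathcal M^\perp}$, and hence $y'+\Omega_{\mathcal M^\perp}\subset X$. This contradicts the maximality of $F$.

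So $G$ lies in finitely many cosets of the stabiliser of $F$. Since $\#G_s=N_s^{r-o(1)}$, the stabiliser has finite index. By \eqref{eq:neat}, distinct eigencharacters remain distinct on it. Therefore $F\otimes\overline\Q$ is the sum of its intersections with the joint eigenspaces of $\alpha$, and $F$ is invariant.

If $F=E$, we are done. Otherwise consider the set of points of $\Omega_{E/F}$ whose whole preimage lies in $X$. It is closed and invariant, and it contains the image of $y$. This image is regular, because a test for $E/F$ gives a test for $E$ with the same cells. By induction the set is all of $\Omega_{E/F}$, and so $X=\Omega_E$.
\end{proof}

\begin{prop}\label{prop:measures}
Let $X\ne\Omega_E$ be closed and invariant. There are a compact set $B\subset V_0$ and proper invariant subspaces $F_1,\ldots,F_j$ of $E$ such that every invariant probability measure on $X$ is carried by $\bigcup_{h\le j}(B+\Omega_{F_h})$.
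\end{prop}

\begin{proof}
There are $j\in\N$ and $0<c<1$ such that
\begin{equation}\label{eq:big}
\Delta_j(x,W)>cW\quad\hbox{for all $x\in X$ and all $W\ge j$.}
\end{equation}
Otherwise we could find $x_s\in X$ and $W_s\ge s$ with $\Delta_s(x_s,W_s)\le W_s/s$. Proposition~\ref{prop:descent}(ii) would then give a regular point in $X$, contrary to Theorem~\ref{th:dense}.

Fix $\Lambda\ge1$, let $W$ be large in terms of $\Lambda$, and put $L=\Lambda W$. The implied constants below do not depend on $\Lambda$, $W$ or $x$. For $x\in X$, let $\cC$ be the family of cells of $x$, for $\tau_1,\ldots,\tau_j$, that meet $[-2L,2L]^r$ and have diameter greater than $cW$. Put $D_C=\min\{\diam C,2L\}$. Proposition~\ref{prop:cells} gives $\sum_{C\in\cC}D_C\ll L$. By \eqref{eq:big}, every lattice point of $[-L,L]^r$ is $W$-close to some $C\in\cC$.

We count the lattice points of $[-L,L]^r$ that are $W$-close to $C$ but do not belong to it. The convex set $C'=C\cap[-2L,2L]^r$ lies, together with its $(W+1)$-neighbourhood, in a box with two sides $O(D_C)$ and the other sides $O(L)$. This box has surface area $O(D_CL^{r-2})$. Since surface area is monotone on convex sets, the $(W+1)$-neighbourhood of $\partial C'$ has volume $O(WD_CL^{r-2})$. This neighbourhood contains the unit cubes centred at the points that we are counting.

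Summing over $C$, we see that all but a proportion $O(1/\Lambda)$ of the lattice points $n\in[-L,L]^r$ belong to a cell of $\cC$. For these, $\Delta_j(\alpha^nx,0)>cW$. Let $\mu$ be an invariant probability measure on $X$. Integrating over $x$, we get
$$
\mu\{x:\,\Delta_j(x,0)\le cW\}\ll1/\Lambda .
$$
Letting $W\to\infty$ and then $\Lambda\to\infty$, we conclude that $\Delta_j(x,0)=\infty$ almost everywhere.

For a test $\tau=(\pi,a)$, all lifts whose cells contain $0$ lie in one compact set $B_\tau\subset\A_K$. So each point has only finitely many such lifts, and almost every $x$ has one whose cell has infinite diameter. By \eqref{eq:norm}, almost every $x$ belongs to one of the sets
$$
X_{\tau,v}=\{x:\,\hbox{$\pi(x)$ has a representative $z\in B_\tau$ with $z_v=0$}\},
$$
where $\tau\in\{\tau_1,\ldots,\tau_j\}$ and $v\in S$. By Poincar\'e recurrence, for almost every $x\in X_{\tau,v}$ and every $n\in\Z^r$ we have $\alpha^{qn}x\in X_{\tau,v}$ for infinitely many $q\in\N$. A class in $\A_K/K$ has at most one representative that vanishes at $v$. Hence $\zeta(n)^qz\in B_\tau$ for these $q$. It follows that $z$ vanishes at every place with nonzero exponent.

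Let $\iota:K\to E$ be an equivariant linear section of $\pi$. Then $\iota(z)$ has a relatively compact orbit, so it lies in the compact set $\iota(B_\tau)\cap V_0$. Since $x\in\iota(z)+\Omega_{\ker\pi}$, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
We recall two standard facts. First, a solenoid has finitely many points of each finite order, so torsion points have finite orbits. Second, the torsion points of a solenoid with an expansive action are dense. Indeed, expansiveness gives finitely many characters whose translates separate points and hence generate $\widehat\Omega$. So $\widehat\Omega$ embeds in some $\Z[1/a]^D$, and the annihilator $\bigcap_qq\widehat\Omega$ of the torsion subgroup is trivial.

We prove the following claim by induction on $\dim\Omega$: there is a finite union $Z'\subset X$ of torsion cosets, in each of which torsion points are dense, that carries every invariant probability measure on $X$. This is clear when $X$ is $\Omega$ or empty, which covers dimension zero. Conditions (a)--(c) are inherited by subgroups of finite index in $\Z^r$ and by closed connected invariant subgroups of $\Omega$. It suffices to prove the claim for a subgroup of finite index, so we may assume \eqref{eq:neat}.

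Let $E$ be the dual space of $\widehat\Omega\otimes\Q$. The inclusion $\widehat\Omega\subset E^*$ is dual to an equivariant surjection $\varpi:\Omega_E\to\Omega$. An invariant measure on $X$ lifts to one on $\varpi^{-1}(X)$, using the Haar measure of $\ker\varpi$. Let $X\ne\Omega$. By Proposition~\ref{prop:measures}, all invariant measures on $X$ are carried by
$$
\bigcup_{h\le j}\big(\varpi(B)+H_h\big),\qquad H_h=\varpi(\Omega_{F_h}).
$$
The $H_h$ are closed connected invariant subgroups of smaller dimension. By expansiveness, $\varpi$ vanishes on a small invariant neighbourhood of $0$ in $V_0$. The quotient of $V_0$ by an open subgroup is a discrete torsion group. Hence $\varpi(B)$ is a finite set of torsion points. For $b\in\varpi(B)$ and $h\le j$, apply the inductive hypothesis to the set $(X-b)\cap H_h$ and the action on $H_h$ of the stabiliser of $b$. The restriction of an invariant measure to $b+H_h$ is invariant under this stabiliser, so the claim follows.

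Clearly $Z'\subset Z$. Conversely, every torsion point of $X$ is an atom of an invariant measure on $X$, so it lies in $Z'$. Thus $Z=Z'$. Finally, suppose that \eqref{eq:density} fails for an open set $U\supset Z$. Then a weak limit of averages over cubes is an invariant measure that gives positive mass to the compact set $X\setminus U$. This is impossible.
\end{proof}

\section{Density modulo one}\label{sec:mod}

In this section $r=3$. For a power of two $N$ we put $\mathcal Q_N=[2\kappa N,6\kappa N]^3\subset\R^3$. Both remaining theorems follow from the next lemma.

\begin{lem}\label{lem:visits}
Let $x_s\in\Omega_E$, and let $N_s\to\infty$ be powers of two. Suppose that, for each test, the cells of $x_s$ that meet $\mathcal Q_{N_s}$ have diameter $o(N_s)$. Then for every nonempty open $U\subset\Omega_E$,
$$
\#\{n\in\Z^3\cap\mathcal Q_{N_s}:\,\alpha^nx_s\in U\}=N_s^{3-o(1)}.
$$
\end{lem}

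\begin{proof}
Let $n_s$ be the centre of $\mathcal Q_{N_s}$. Apply Proposition~\ref{prop:descent} to $B_s=\{\alpha^{n_s}x_s\}$ and the identity map. There is $L$ such that for all large $s$ and all $m\in G_s$ we have $\alpha^{n_s+m+n}x_s\in U$ for some $|n|\le L$. Otherwise part (ii) of that proposition would give a regular point whose orbit misses $U$, contrary to Theorem~\ref{th:dense}. So the number of visits is at least $\#G_s/(2L+1)^3$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:alg}]
The hypotheses are preserved when all multipliers are raised to the same power, so we may assume \eqref{eq:neat}. Let $K_i=\Q(\lambda_i,\mu_i,\nu_i)$, let $\zeta_i(l,m,n)=\lambda_i^l\mu_i^m\nu_i^n$, and let $E=\bigoplus_iK_i^{h_i}$. Let $v_i$ be the place given by the inclusion $K_i\subset\R$. Let $x\in\Omega_E$ be the point whose $(i,j)$ coordinate is represented by the adele equal to $\xi_{ij}$ at $v_i$ and to $0$ elsewhere. Applying the character $\psi\circ\mathrm{Tr}_{K_i/\Q}$ in each coordinate, we get a continuous surjection from $\Omega_E$ to $\T^{h_1+\cdots+h_k}$. It sends the orbit of $x$ to the vectors in the theorem. So it is enough to check the hypothesis of Lemma~\ref{lem:visits} for $x_s=x$ and $N_s=2^s$.

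By (b), the simple modules $K_i$ are pairwise non-isomorphic. Hence the map $\pi$ of a test is a nonzero $K_i$-linear form on one of the $K_i^{h_i}$. The point $\pi(x)$ is represented by an adele that is equal to a real algebraic number $\eta$ at $v_i$ and to $0$ elsewhere. By (c), $\eta\notin K_i$. The lifts $z$ of $x$ are obtained by subtracting elements $b\in\cO_S$ from this adele.

Suppose that the cell of such a lift meets $\mathcal Q_N$. Then $|(b,1)|_S\le e^{O(N)}$. Also $|\eta-b|<ae^{-cN}$ for a constant $c>0$, because the multipliers exceed one in absolute value. Since $\eta\ne b$, any given $b$ occurs for only finitely many $N$. Now apply Theorem~\ref{th:sub} to the points $(b,1)$, with the forms $X_1-\eta X_2,\ X_2$ at $v_i$ and $X_1,X_2$ at the other places of $S$. For each $\epsilon>0$ and all but finitely many $b$,
$$
\prod_{v\in S}|z_v|_v^{d_v}\ge|(b,1)|_S^{-\epsilon}.
$$
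By \eqref{eq:norm}, the cell has diameter $O(\epsilon N)$ when $N$ is large, as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:real}]
Let $p_1,p_2,p_3$ be the generators, let $\zeta(n)=p_1^{n_1}p_2^{n_2}p_3^{n_3}$, and let $E=\Q^k$. Suppose that the theorem fails. Then for each $s\in\N$ there are $\xi_s\in\R^k$ and $M_s\ge s$ for which (i) fails and (ii) fails with $c=1/s$ and $Q=s$. Let $N_s$ be the largest power of two with $(p_1p_2p_3)^{8\kappa N_s}\le M_s$, so that $N_s\asymp\log M_s$. Let $x_s$ be the image of $\xi_s\in\R^k\subset E_\A$ in $\Omega_E$. If the hypothesis of Lemma~\ref{lem:visits} held, then (i) would hold for large $s$.

Hence there is a test $(\pi,a)$ such that, along a subsequence, some cell $C(z)$ of $x_s$ contains points $w,w'\in[N_s,7\kappa N_s]^3$ with $|w-w'|\gg N_s$. Here $z_\infty=\pi(\xi_s)-b$ and $z_p=-b$ for $p<\infty$, where $b\in\Z[1/(p_1p_2p_3)]$. Let $n$ be the coordinatewise minimum of $w$ and $w'$, rounded up, and let $\gamma=\zeta(n)$. Then $\gamma\in\Sigma$ and $\gamma\le M_s$.

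The generators are coprime, so for finite $p\in S$ the exponent $\chi_p$ is a negative multiple of one coordinate. Therefore $\chi_p(n)\le\max\{\chi_p(w),\chi_p(w')\}$, and $|\gamma b|_p<a$. On the other hand,
$$
\chi_\infty(w)+\chi_\infty(w')-2\chi_\infty(n)=\sum_{i=1}^3|w_i-w'_i|\log p_i+O(1)\gg N_s ,
$$
so that $|\gamma\pi(\xi_s)-\gamma b|\le aM_s^{-c'}$ with $c'>0$ independent of $s$. There is $q\in\N$, depending only on the test, such that $q\gamma b\in\Z$ and $q\pi$ has integer coefficients. Then $\|\gamma\,q\pi(\xi_s)\|_\T\le qaM_s^{-c'}$. For large $s$ this gives (ii) with $c=1/s$ and $Q=s$, which is a contradiction.
\end{proof}

\end{document}
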